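\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb}
\newcommand\frg{{\mathfrak g}}
\newcommand\bbC{{\mathbb C}}
\newcommand\bbZ{{\mathbb Z}}
\newcommand\la{{\lambda}}
\newcommand\eps{{\varepsilon}}
\newcommand\Ind{{\operatorname{Ind}}}
\newcommand\sgn{{\operatorname{sgn}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[An isolated representation of complex $F_4$]{An isolated unitary representation of complex $F_4$\\ that is not unipotent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an isolated point in the unitary dual of the complex Lie group of Type $F_4$ which has non-maximal annihilator and is not weakly unipotent. This disproves the conjecture, going back to Vogan, that the unitary dual of a complex reductive group is generated from unipotent representations by unitary induction and complementary series.
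\end{abstract}

\maketitle

\section{Introduction}
Since the 1980s, work on the unitary dual $\widehat G$ of a complex reductive group has been organized around the {\bf unipotent representations}. Barbasch and Vogan \cite{BV} defined the special unipotent ones. Vogan \cite{V3} then proposed that a somewhat larger finite set, again with maximal annihilators, should generate $\widehat G$.

\begin{conjecture}[{\cite[Chapter 6]{V3}; see \cite[Section 1.2]{LMBM}, \cite[Conjecture 1.7]{DMB}}]\label{conj}
Every irreducible unitary representation of a connected complex reductive group is obtained from a unipotent representation of a Levi subgroup, tensored with a unitary character, by unitary induction, complementary series, and passage to direct summands.
\end{conjecture}

Losev, Mason-Brown and Matvieievskyi \cite{LMBM} gave a general definition of unipotent representations for complex groups, and Davis and Mason-Brown \cite{DMB} proved that all of them are unitary. What remained of the program was the exhaustion statement above.

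\medskip
The known classifications have the predicted form. They cover rank two \cite{Du}, $GL(n,\bbC)$ \cite{V2}, the classical groups \cite{B} and the spin groups \cite{WZ}. For the larger exceptional groups, the main evidence comes from the {\bf Dirac series}, whose infinitesimal characters are regular and half-integral. Barbasch and Pand\v zi\'c \cite{BP} predicted that these are all unitarily induced from unipotent representations. This was checked type by type (see \cite{BDW,DD,DW}), and Barbasch and Wong \cite{BW} completed the check with $E_8$.

\medskip
The argument of \cite{BW} transfers non-unitarity from a Levi subgroup to $G$ through bottom layer $K$-types. The transfer can fail when the lowest $K$-type is small. In \cite{BW}, most such parameters are discarded because their infinitesimal characters are not regular and half-integral. In this paper we show that a parameter of this kind, with denominator $3$, gives a unitary representation that Conjecture \ref{conj} does not account for. We use Zhelobenko parameters and Bourbaki's coordinates.

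\begin{theorem}[Propositions \ref{prop-unitary}, \ref{prop-isolated} and \ref{prop-notunip}]\label{thm-main}
Let $G$ be the complex Lie group of Type $F_4$, and let
$$\pi=J\left(\tfrac16(13,5,3,1),\ \tfrac16(1,5,3,13)\right).$$
It has lowest $K$-type $2\omega_1$ and infinitesimal character $(\la,\la)$, where $\la=\frac13(\rho+\omega_4)$.
\begin{itemize}
\item[(a)] $\pi$ is unitary.
\item[(b)] $\pi$ is an isolated point of $\widehat G$ in the Fell topology.
\item[(c)] Neither the left nor the right annihilator of $\pi$ is a maximal ideal. Moreover, $\pi$ is not weakly unipotent, and it lies in no Arthur packet.
\end{itemize}
\end{theorem}

By a complementary series we mean any continuous family of unitary representations with varying infinitesimal character, together with the composition factors at its ends. An isolated representation cannot arise in this way, nor by unitary induction from a proper parabolic subgroup. Hence:

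\begin{corollary}\label{cor-main}
Conjecture \ref{conj} is false for complex $F_4$. It is false for every definition of unipotent representations that requires maximal annihilators, or that requires weak unipotence. In particular, the desiderata {\rm (3)} and {\rm (4)} of \cite[Section 1.2]{LMBM} cannot both hold.
\end{corollary}

The corollary applies to the definition in \cite{LMBM}, whose ideals are maximal by \cite{LMBM,MBM}. The formulation in \cite{DMB} also allows cohomological induction, which adds nothing for complex groups, and a generalized notion of complementary series, which is left unspecified there. The corollary applies to any such notion that deforms through unitary representations.

\medskip
The proof uses no computer calculation. We realize $\pi$ inside a module induced from a {\it non-unitary} Hermitian representation of a Levi subgroup of Type $C_3$. We then show that the other three composition factors account for the whole negative part of the induced form. The tools are Vogan's signature calculus \cite{V1} and the known spectrum of one degenerate principal series of $Sp(6,\bbC)$. Remark \ref{rmk-origin} records the results that suggested the parameter.

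\section{Preliminaries}
\subsection{Complex groups}
From now on $G$ is the complex group of Type $F_4$, viewed as a real group, and $K$ is a maximal compact subgroup. The roots are
$$\pm e_i\pm e_j,\qquad \pm e_i,\qquad \tfrac12(\pm1,\pm1,\pm1,\pm1),$$
with the standard inner product. The root lattice $\Lambda$ equals the weight lattice, and the Weyl group $W$ contains $-1$.

For $\la_L-\la_R\in\Lambda$, let $X(\la_L,\la_R)$ be the principal series induced from the character of the Cartan subgroup with compact part $\la_L-\la_R$ and split part $\la_L+\la_R$. Let $J(\la_L,\la_R)$ be its composition factor containing the $K$-type of extremal weight $\la_L-\la_R$. Sums and equalities of modules are taken in the Grothendieck group.

\begin{theorem}[Zhelobenko \cite{Zh}]\label{thm-Zh}
Every irreducible $(\frg,K)$-module is some $J(\la_L,\la_R)$, and the pair is unique up to the diagonal action of $W$. The class of $X(\la_L,\la_R)$ depends only on the $W$-orbit of the pair. Each of its $K$-types has $\la_L-\la_R$ as a weight. For real parameters, the Hermitian dual of $J(\la_L,\la_R)$ is $J(-\la_R,-\la_L)$.
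\end{theorem}

Composition series are governed by Verma modules \cite{BG,Jo,Ja}, whose multiplicities depend only on the integral root system \cite{So}. We need only the following case.

\begin{theorem}\label{thm-mult}
Let $\la_L,\la_R$ be regular, with $\la_L-\la_R\in\Lambda$. Let $\Delta'$ be their common integral root system, and $W'$ its Weyl group. Suppose that both are dominant for one positive system of $\Delta'$, and that $\Delta'$ has only factors of Type $A_1$ and $A_2$. Then for $x\in W'$,
$$X(\la_L,x\la_R)=\sum_{y\ge x}J(\la_L,y\la_R),\qquad
J(\la_L,x\la_R)=\sum_{y\ge x}\sgn(xy)\,X(\la_L,y\la_R),$$
where $\ge$ is the Bruhat order of $W'$.
\end{theorem}

\subsection{Signatures}
Let $V$ be a $(\frg,K)$-module of finite length with a nondegenerate invariant Hermitian form. Write $V^-$ for the $K$-character of a maximal negative definite $K$-invariant subspace. If $V$ is induced from a Hermitian module $\sigma$ of a Levi subgroup $M$, then the induced form is nondegenerate, and
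\begin{equation}\label{eq-indsig}
V^-=\Ind_{K\cap M}^K(\sigma^-).
\end{equation}

\begin{lemma}[{\cite[Section 3]{V1}}]\label{lem-sig}
Suppose that $V$ has no repeated composition factor. Then its non-Hermitian factors occur in Hermitian dual pairs $\{J,J^h\}$, and each Hermitian factor has a nonzero invariant form, such that
$$V^-=\sum_{\{J,J^h\}}J|_K\ +\sum_{J\ \mathrm{Hermitian}}J^-.$$
More generally, let $V_\eps$ be an analytic family of modules with invariant forms, nondegenerate for small $\eps>0$. If $V_0$ has no repeated composition factor, the same formula gives $V_\eps^-$ for small $\eps>0$ in terms of the factors of $V_0$.
\end{lemma}
\begin{proof}
An irreducible submodule $U$ of $V$ is either nondegenerate or isotropic. In the first case it splits off. In the second, $V/U^\perp\cong U^h$, the pair contributes $U|_K$, and we pass to $U^\perp/U$. For a family, the signature at small $\eps>0$ is the sum of the signatures of the layers of the Jantzen filtration of $V_0$. Apply the first statement to each layer.
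\end{proof}

\subsection{The Fell topology}
The next lemma is due to Mili\v ci\'c \cite{Mi}; see also \cite{V4}. We include a proof.

\begin{lemma}\label{lem-fell}
Let $\pi_n\to\pi$ in $\widehat G$.
\begin{itemize}
\item[(a)] Along a subsequence, $\pi_n=J(\la_L+\eps_n,\la_R+\eps_n)$ with $\eps_n\to0$, where $(\la_L,\la_R)$ represents the infinitesimal character of $\pi$.
\item[(b)] Suppose that the characters of $\pi_n$ converge to a finite sum $\Theta=\sum m_iJ_i$ of distinct irreducible characters, with all $m_i\ne0$. Then every $J_i$ is unitary, and $\pi$ is one of them.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\mathcal H$ be the $*$-algebra of $K$-bi-finite functions in $C_c^\infty(G)$. For $f\in\mathcal H$ we have $\liminf\|\pi_n(f)\|\ge\|\pi(f)\|$.

(a) By this inequality, a fixed $K$-type of $\pi$ occurs in $\pi_n$ for large $n$. So the compact part of the parameter of $\pi_n$ takes finitely many values. The infinitesimal character is continuous on $\widehat G$ \cite{BD}, so the parameters are bounded. Pass to a convergent subsequence.

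(b) The functional $\Theta$ is a trace on $\mathcal H$, and $\Theta(f^**f)\ge0$. Fix a finite set $S$ of K-types, and let $\mathcal H_S$ be the corresponding corner of $\mathcal H$. By the density theorem, $\mathcal H_S$ maps onto $\bigoplus_i\operatorname{End}(J_i^S)$, where $J_i^S$ is the $S$-isotypic part. The kernel is the radical of the form $\Theta(f^**g)$, so it is stable under $*$. The quotient is a finite-dimensional $*$-algebra with a faithful positive trace, hence a $C^*$-algebra. Thus $J_i^S$ is a $*$-representation for an inner product that is unique up to scale. Letting $S$ grow shows that $J_i$ is unitary.

If $\pi$ were not among the $J_i$, some $f\in\mathcal H$ would kill every $J_i$ but not $\pi$. Then $\|\pi_n(f)\|^2\le\operatorname{tr}\pi_n(f^**f)\to0$, a contradiction.
\end{proof}

\subsection{The infinitesimal character}
Put $\la=\frac13(\rho+\omega_4)=\frac16(13,5,3,1)$. Its pairings with the coroots are, up to sign, the numbers $\la_i\pm\la_j$, $2\la_i$ and $\la_1\pm\la_2\pm\la_3\pm\la_4$. None is zero, and exactly six are integers. The integral root system is $\Delta_\la=\Delta_1\times\Delta_2$, where both factors have Type $A_2$:
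$$\begin{array}{c|l|c}
&\text{simple roots}&\text{pairing of $\la$ with their coroots}\\ \hline
\Delta_1\ (\text{long})& a=e_2+e_4,\quad b=e_1-e_4&1,\ 2\\
\Delta_2\ (\text{short})& c=e_3,\quad d=\frac12(1,-1,-1,1)&1,\ 1
\end{array}$$
Let $W_\la=W_1\times W_2$ be its Weyl group. Since $\Lambda$ is the root lattice, $W_\la=\{y\in W:\la-y\la\in\Lambda\}$. For $y\in W_\la$, write
$$X(y)=X(\la,y\la),\qquad J(y)=J(\la,y\la).$$
These $J(y)$ are all the irreducible modules with infinitesimal character $(\la,\la)$. The module in Theorem \ref{thm-main} is
$$\pi=J(s_b).$$
Since $-1\in W$, the Hermitian dual of $J(y)$ is $J(y^{-1})$. In particular, $J(s_as_b)$ and $J(s_bs_a)$ form a non-Hermitian pair.

The lowest $K$-type of $J(y)$ has extremal weight $\la-y\la$. For $y\in W_1$ these weights are:
\begin{equation}\label{eq-table}
\begin{array}{c|cccccc}
y&e&s_a&s_b&s_as_b&s_bs_a&s_{a+b}\\ \hline
\la-y\la&0&a&2b&3a+2b&a+3b&3a+3b\\
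\|\la-y\la\|^2&0&2&8&14&14&18
\end{array}
\end{equation}
For $y\in W_2$ of length $0,1,2,3$, the squared norm is $0,1,3,4$ respectively. For a product $y_1y_2\in W_1\times W_2$ the squared norms add.

Let $L$ be the Levi subgroup with roots $\Delta_2$, namely the roots orthogonal to $a$ and $b$. Put $\rho_L=c+d$, so that
$$\la=\rho_L+\xi,\qquad \xi=\tfrac43a+\tfrac53b.$$
For $\xi_L,\xi_R$ in the span of $a,b$ with $\xi_L-\xi_R\in\Lambda$, let $I(\xi_L,\xi_R)$ be the class of the module induced from the character $(\xi_L,\xi_R)$ of $L$. Then
$$I(\xi_L,\xi_R)=\sum_{w\in W_2}\sgn(w)X(\rho_L+\xi_L,w\rho_L+\xi_R),\qquad I(\xi_L,\xi_R)|_K=E(\xi_L-\xi_R),$$
where $E(\mu):=\Ind_{K\cap L}^K\bbC_\mu$. Both $I$ and $E$ are invariant under $W_1$ and under $-1$. For $x\in W_1$ put $I(x)=I(\xi,x\xi)$. Theorem \ref{thm-mult} gives
\begin{equation}\label{eq-I}
I(x)=\sum_{w\in W_2}\sgn(w)X(xw)=\sum_{y\in W_1,\ y\ge x}J(y).
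\end{equation}

\subsection{General strategy}
The proof has three steps.
\begin{itemize}
\item[(i)] We realize $I(s_b)$ as a Hermitian module induced from Type $C_3$. Its negative part turns out to be $I(s_bs_a)|_K$, and this forces $\pi$ to be unitary (Section \ref{sec-C}).
\item[(ii)] We show that $J(e)$, $J(s_bs_c)$ and $J(s_bs_d)$ are not unitary (Section \ref{sec-A}).
\item[(iii)] We show that any limit of other irreducible modules which contains $\pi$ also contains one of these three, or a non-Hermitian module. So $\pi$ is isolated (Section \ref{sec-iso}).
\end{itemize}

\section{The Type $C_3$ Levi subgroup}\label{sec-C}
The goal of this section is:

\begin{proposition}\label{prop-unitary}
The module $\pi=J(s_b)$ is unitary.
\end{proposition}

\subsection{A degenerate principal series}
Let $M\supset L$ be the Levi subgroup whose roots are orthogonal to $b$. These roots are $\pm2f_i$ and $\pm f_i\pm f_j$, where
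$$f_1=\tfrac12(e_1+e_4),\qquad f_2=\tfrac12(e_2+e_3),\qquad f_3=\tfrac12(e_2-e_3).$$
Thus $M=Sp(6,\bbC)\cdot\bbC^*$. Since $d=f_1-f_2$ and $c=f_2-f_3$, the group $L$ is the Siegel Levi subgroup of $M$. Put
$$\kappa=f_1+f_2+f_3=a+\tfrac12b.$$
Let $\sigma_t$ be the spherical representation of $M$ induced from the character $(t\kappa,t\kappa)$ of $L$. Its infinitesimal character is $(t+1,t,t-1)$ in the basis $f_i$, on both sides.

As a representation of the compact group $Sp(3)$, the module $\sigma_t$ is $\Ind_{U(3)}^{Sp(3)}\mathbf 1$. It is the multiplicity-free sum of the types $V_m$ of highest weight $2m_1f_1+2m_2f_2+2m_3f_3$, for integers $m_1\ge m_2\ge m_3\ge0$. Schlichtkrull's extension of the Cartan--Helgason theorem \cite{Sch} gives
\begin{equation}\label{eq-det}
\Ind_{U(3)}^{Sp(3)}\bbC_{2\kappa}=\bigoplus_{m_3\ge1}V_m.
\end{equation}
Normalize the intertwining operator $\sigma_t\to\sigma_{-t}$ to be $1$ on the spherical vector. By \cite{Sa,BOO}, it acts on $V_m$ by
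\begin{equation}\label{eq-p}
p_m(t)=\prod_{j=1}^3\ \prod_{i=0}^{m_j-1}\frac{i+\frac{5-j}2-t}{i+\frac{5-j}2+t}.
\end{equation}
(To compare normalizations: raising $m_j$ from $i$ to $i+1$ increases the Casimir eigenvalue by a fixed multiple of $i+\frac{5-j}2$, and the trivial representation occurs at $t=2$.) For $t>0$ with $t\notin\frac12\bbZ$, these scalars define a nondegenerate invariant Hermitian form on $\sigma_t$. The form is positive definite if $t<1$. If $1<t<\frac32$, it is negative exactly on the $V_m$ with $m_3\ge1$.

Let $\chi$ be the unitary character $(\frac12b,-\frac12b)$ of $M$. For such $t$ and $k\in\bbZ$, define the Hermitian module
$$Y(k,t)=\Ind_{MN}^G(\sigma_t\otimes\chi^k\otimes\mathbf 1).$$
Its class is $I(t\kappa+\frac k2b,\ t\kappa-\frac k2b)$. The element $-s_{a+b}$ exchanges $a$ and $b$, so
$$\xi=\tfrac43\kappa+b,\qquad s_a\xi=\tfrac13\kappa+\tfrac32b,\qquad -s_{a+b}\,\xi=\tfrac53\kappa+\tfrac12b.$$
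Conjugating by $e$, $s_a$ and $-s_{a+b}$ respectively, we obtain
\begin{equation}\label{eq-Y}
I(s_b)=Y(2,\tfrac43),\qquad I(s_{a+b})=Y(3,\tfrac13),\qquad I(s_a)=Y(1,\tfrac53).
\end{equation}

\subsection{Proof of Proposition \ref{prop-unitary}}
Let $Y=Y(2,\frac43)$. By \eqref{eq-indsig}, \eqref{eq-det} and induction in stages,
$$Y^-=E(2b+2\kappa)=E(2a+3b).$$
Now $s_a(2a+3b)=a+3b$, which is the weight attached to $s_bs_a$ in \eqref{eq-table}. So \eqref{eq-I} gives
\begin{equation}\label{eq-neg1}
Y^-=I(s_bs_a)|_K=J(s_bs_a)|_K+J(s_{a+b})|_K.
\end{equation}
On the other hand, by \eqref{eq-I} and \eqref{eq-Y}, the composition factors of $Y$ are $\pi$, $J(s_{a+b})$ and the non-Hermitian pair $J(s_as_b),J(s_bs_a)$. By Lemma \ref{lem-sig}, there are nonzero forms on $\pi$ and $J(s_{a+b})$ with
\begin{equation}\label{eq-neg2}
Y^-=J(s_bs_a)|_K+\pi^-+J(s_{a+b})^-.
\end{equation}
Comparing \eqref{eq-neg1} with \eqref{eq-neg2},
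\begin{equation}\label{eq-key}
\pi^-+J(s_{a+b})^-=J(s_{a+b})|_K.
\end{equation}
The module $J(s_{a+b})=I(s_{a+b})=Y(3,\frac13)$ is irreducible and unitary, so every nonzero invariant form on it is definite. If the form in \eqref{eq-key} is negative definite, then $\pi^-=0$ and we are done.

Suppose instead that it is positive definite. Then $\pi^-=E(3a+3b)$, so $\pi|_K$ contains $E(3a+3b)$. We rule this out by comparing growth. Let $L_a$ be the Levi subgroup whose roots are orthogonal to $a+2b$. Its root system is $\{\pm a\}\cup\Delta_2$. Since $\langle\la,a^\vee\rangle=1$,
\begin{equation}\label{eq-La}
I(e)-I(s_a)=J(e)+\pi
\end{equation}
is the class of a spherical module induced from a character of $L_a$. Hence $\pi|_K$ is contained in $\Ind_{K\cap L_a}^K\mathbf 1$.

We have $\dim K/(K\cap L_a)=40$ and $\dim K/(K\cap L)=42$. By Weyl's law, the sum of the Casimir eigenspaces with eigenvalue at most $R$ has dimension $O(R^{20})$ in $\pi$. In $E(3a+3b)$, its dimension is asymptotic to a positive multiple of $R^{21}$. This is a contradiction. \qed

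\section{Type $A$ Levi subgroups}\label{sec-A}
Here we exclude the three Hermitian modules that are needed for isolation.

\begin{proposition}\label{prop-non}
The modules $J(e)$, $J(s_bs_c)$ and $J(s_bs_d)$ are not unitary.
\end{proposition}

We use the rank one formula. Let $X(\nu,\nu)$ be a spherical principal series of $SL(2,\bbC)$ with $\langle\nu,\alpha^\vee\rangle=v$. Its normalized intertwining operator acts on the type of dimension $2m+1$ by
\begin{equation}\label{eq-q}
q_m(v)=\prod_{i=1}^m\frac{i-v}{i+v}.
\end{equation}

\subsection{Type $\widetilde A_2$: the module $J(e)$}
The non-unitarity certificates will be the $K$-types
$$\delta_1=V(\omega_1)\quad(\dim 52),\qquad \delta_2=V(2\omega_4)\quad(\dim 324).$$
Let $SU(2)$ be the subgroup attached to $b$. Label the representations of $SU(2)\times Sp(3)$ by their dimensions, with $14=V(1,1,0)$ and $14'=V(1,1,1)$. The $26$-dimensional representation of $K$ restricts to $(2,6)+(1,14)$, and its symmetric square is $324+26+1$. Thus
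\begin{equation}\label{eq-branch}
\begin{aligned}
\delta_1&=(3,1)+(1,21)+(2,14'),\\
\delta_2&=(3,21)+(1,90)+(1,1)+(1,14)+(2,64)+(2,14'),
\end{aligned}
\end{equation}
the first line being the usual decomposition of the adjoint representation. The $Sp(3)$-types here that have a $U(3)$-fixed vector are
$$1=V_{(0,0,0)},\qquad 21=V_{(1,0,0)},\qquad 90=V_{(1,1,0)}.$$

Let $Q$ be the parabolic subgroup with Levi factor $L$ for which $\xi$ is dominant. For small $\eps\ge0$, let $S_\eps$ be induced from the character $((1-\eps)\xi,(1-\eps)\xi)$ of $Q$. Then $S_0$ has class $I(e)$. The long intertwining operator $A_\eps$, normalized to be $1$ on the spherical vector, defines an invariant Hermitian form on $S_\eps$.

The relative root system of $L$ has Type $G_2$, and its Weyl group is realized in $W$ by $\pm W_1$. So $A_\eps$ is a product of six operators induced from Levi subgroups of relative rank one \cite{KS}.
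\begin{itemize}
\item Three come from conjugates of $L_a$. They have eigenvalues \eqref{eq-q}, with $v$ equal to $1-\eps$ times
$$(\xi,a)=1,\qquad(\xi,b)=2,\qquad(\xi,a+b)=3.$$
\item Three come from conjugates of $M$. They have eigenvalues \eqref{eq-p}, with $t$ equal to $1-\eps$ times
$$\tfrac13(\xi,b-a)=\tfrac13,\qquad\tfrac13(\xi,2a+b)=\tfrac43,\qquad\tfrac13(\xi,a+2b)=\tfrac53.$$
\end{itemize}
In particular, the form is analytic at $\eps=0$ and nondegenerate for small $\eps>0$.

By Frobenius reciprocity and \eqref{eq-branch}, the multiplicity spaces of $\delta_1$ and $\delta_2$ in $S_\eps$ have dimensions $2$ and $3$. On them, the two kinds of factors have the following eigenvalues:
$$\begin{array}{c|c|c}
&\text{factor of type }L_a&\text{factor of type }M\\ \hline
\delta_1&1,\ q_1(v)&1,\ p_{(1,0,0)}(t)\\
\delta_2&1,\ 1,\ q_1(v)&1,\ p_{(1,0,0)}(t),\ p_{(1,1,0)}(t)
\end{array}$$
So the determinant of $A_\eps$ on the sum of the two multiplicity spaces is
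$$\prod_v\left(\frac{1-v}{1+v}\right)^2\ \prod_t\left(\frac{2-t}{2+t}\right)^3\frac{\frac32-t}{\frac32+t}.$$
All three values of $t$ are less than $2$, and exactly one exceeds $\frac32$. The determinant is therefore negative for small $\eps>0$. Hence the form has an {\it odd} number of negative eigenvalues on these spaces.

The weights of $\delta_1$ and $\delta_2$ have squared norm at most $4$. By \eqref{eq-table}, the only composition factors of $I(e)$ that can contain them are $J(e)$ and $J(s_a)$. For the same reason, their isotypic parts in $I(s_a)=Y(1,\frac53)$ lie entirely in $J(s_a)$.

By \eqref{eq-branch}, each of $\delta_1,\delta_2$ occurs once in $Y(1,\frac53)$. They come from the summands $(3,1)$ and $(3,21)$ respectively. The induced form is positive on both, because $p_{(0,0,0)}=1$ and $p_{(1,0,0)}(\frac53)=\frac1{11}$. By Lemma \ref{lem-sig}, any nonzero invariant form on $J(s_a)$ has the same sign on $\delta_1$ and $\delta_2$.

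Now apply Lemma \ref{lem-sig} to the family $S_\eps$. The factor $J(s_a)$ contributes either $0$ or $2$ negative eigenvalues, so $J(e)$ contributes an odd number. But the form on $J(e)$ is positive on the spherical vector. So $J(e)$ is not unitary.

\subsection{Type $A_1\times\widetilde A_1$: the modules $J(s_bs_c)$ and $J(s_bs_d)$}
This is a bottom layer argument of the kind used in \cite{B,BW}. We have $\la=b+\frac73f_1+\frac43f_2+\frac13f_3$. After conjugating by the Weyl group of $M$, both parameters take the form $(\nu+\frac12\mu,\ \nu-\frac12\mu)$, where $\mu=2b+f_1+f_2$ and
$$\nu=\begin{cases}\frac56(f_1-f_2)+\frac73f_3&\text{for }s_bs_c,\\[3pt]
\frac{11}6(f_1-f_2)+\frac13f_3&\text{for }s_bs_d.\end{cases}$$
The roots orthogonal to $\mu$ are $\pm d=\pm(f_1-f_2)$ and $\pm2f_3$, and $\nu$ lies in their span. The pairings of $\nu$ with the two coroots are $(\frac53,\frac73)$ in the first case and $(\frac{11}3,\frac13)$ in the second. None is an integer.

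So the standard module has the class of a Hermitian module induced from this Levi subgroup. The inducing module is an irreducible spherical principal series, twisted by a unitary character. Since $\langle\nu,d^\vee\rangle>1$, formula \eqref{eq-q} shows that its form is positive on the type $\mu$ and negative on the type $\mu+d$.

Both $\mu$ and $\mu+d$ are dominant for the simple system $\frac12b-\kappa,\ 2f_3,\ c,\ d$ of $F_4$. By \eqref{eq-indsig}, the induced form is indefinite on the sum of the two corresponding $K$-isotypic spaces. We have $\|\mu\|^2=9$ and $\|\mu+d\|^2=10$. Every other composition factor is some $J(y)$ with $y$ strictly larger in the Bruhat order, and then $\|\la-y\la\|^2\ge11$. So both isotypic spaces lie in the lowest $K$-type subquotient. By Lemma \ref{lem-sig}, that subquotient is not unitary.

\medskip
Proposition \ref{prop-non} is proved. \qed

\section{Isolation and its consequences}\label{sec-iso}

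\begin{proposition}\label{prop-isolated}
The representation $\pi$ is isolated in $\widehat G$.
\end{proposition}
\begin{proof}
Suppose that $\pi_n\to\pi$ in $\widehat G$, with $\pi_n\ne\pi$. By Lemma \ref{lem-fell}(a) we may assume that
$$\pi_n=J(\la+\eps_n,\ y_0\la+\eps_n),\qquad y_0\in W_\la,\qquad\eps_n\to0.$$
For large $n$, the integral root system of $\la+\eps_n$ consists of the roots in $\Delta_\la$ orthogonal to $\eps_n$. Passing to a subsequence, we may assume that it is a fixed subsystem $\Delta'=\Delta_1'\times\Delta_2'$. Each $\Delta_i'$ is empty, a pair of opposite roots, or all of $\Delta_i$.

Let $W'$ be the Weyl group of $\Delta'$; it fixes $\eps_n$. Write $y_0=xz$, where $x\in W'$ and $z\la$ is dominant for $\Delta'\cap\Delta_\la^+$. Apply Theorem \ref{thm-mult} to $\pi_n$. Since principal series characters depend continuously on the parameter, the characters of $\pi_n$ converge to
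$$\Theta=\sum_{u\in W',\ u\ge x}\sgn(xu)\,X(uz).$$
The map $u\mapsto uz$ from $W'$ to $W_\la$ preserves the Bruhat order. So $J(y_0)$ occurs in $\Theta$ with coefficient $1$, and $J(y)$ can occur only if $y\ge y_0$.

By Lemma \ref{lem-fell}(b), $\pi=J(s_b)$ occurs in $\Theta$, and all constituents of $\Theta$ are unitary. Hence $y_0=e$ or $y_0=s_b$. The first case contradicts Proposition \ref{prop-non}, so $y_0=s_b$.

The Bruhat order on $W_1\times W_2$ is the product order. Therefore the coefficient of $J(y_1y_2)$ in $\Theta$ is a product $\theta_1(y_1)\theta_2(y_2)$, where $\theta_i$ depends only on $\Delta_i'$. The pairings of $s_b\la$ with the coroots of $a,b,a+b$ are $3,-2,1$. Expanding by Theorem \ref{thm-mult}, we find that $\theta_1$ and $\theta_2$ are the indicator functions of the following sets:
$$\begin{array}{c|l}
\Delta_1'&\text{support of }\theta_1\\ \hline
\emptyset&s_b,\ s_as_b,\ s_bs_a,\ s_{a+b}\\
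\pm b&s_b,\ s_as_b,\ s_bs_a,\ s_{a+b}\\
\pm a&s_b,\ s_bs_a\\
\pm(a+b)&s_b,\ s_as_b\\
\Delta_1&s_b
\end{array}\qquad\quad
\begin{array}{c|l}
\Delta_2'&\text{support of }\theta_2\\ \hline
\emptyset&W_2\\
\pm c&e,\ s_d\\
\pm d&e,\ s_c\\
\pm(c+d)&W_2\setminus\{s_{c+d}\}\\
\Delta_2&e
\end{array}$$
If $\Delta_1'\ne\Delta_1$, then $\Theta$ contains $J(s_as_b)$ or $J(s_bs_a)$, neither of which is Hermitian. If $\Delta_2'\ne\Delta_2$, then $\Theta$ contains $J(s_bs_c)$ or $J(s_bs_d)$, contrary to Proposition \ref{prop-non}. So $\Delta'=\Delta_\la$. This system has rank $4$, so $\eps_n=0$ and $\pi_n=\pi$, a contradiction.
\end{proof}

Recall from \cite[Definition 8.16]{V1} that a module with real infinitesimal character is {\bf weakly unipotent} if tensoring it with a finite-dimensional module never produces a composition factor whose infinitesimal character has smaller norm.

\begin{proposition}\label{prop-notunip}
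Neither annihilator of $\pi$ is maximal. The module $\pi$ is not weakly unipotent, and it lies in no Arthur packet.
\end{proposition}
\begin{proof}
Up to an anti-automorphism of the enveloping algebra, the two annihilators of $J(y)$ are those of the simple modules of highest weights $y\la-\rho$ and $y^{-1}\la-\rho$ \cite{Jo,Ja}. Since $\la$ is regular, the maximal ideal has $\tau$-invariant $\{a,b,c,d\}$. For $y=s_b$, both ideals have $\tau$-invariant $\{a,c,d\}$.

Next, put $\la'=\la-\frac12(1,1,-1,-1)=\frac13(5,1,3,2)$. Its pairings with the coroots of $a,b,c,d$ are $1,1,2,1$. So $\la'$ is regular and dominant for $\Delta_\la$, and translation from $\la$ to $\la'$ is an equivalence of categories. Thus the tensor product of $\pi$ with a $26$-dimensional module has a composition factor of infinitesimal character $(\la',\la)$. But $\|\la'\|^2=\frac{13}3<\frac{17}3=\|\la\|^2$.

Finally, the real part of the infinitesimal character of an Arthur parameter of $G$ lies in $\frac12\Lambda\times\frac12\Lambda$, whereas $2\la\notin\Lambda$.
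\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
Every member of a complementary series, and every composition factor at one of its ends, is a limit of irreducible unitary representations with other infinitesimal characters. By Proposition \ref{prop-isolated}, $\pi$ does not arise in this way.

Suppose that $\pi$ is a summand of $\Ind_P^G\sigma$, with $P$ proper and $\sigma$ irreducible and unitary. Twist $\sigma$ by nontrivial unitary characters of the split center that tend to $1$. By continuity of induction, $\pi$ is then a limit of irreducible unitary representations with non-real infinitesimal character. This again contradicts Proposition \ref{prop-isolated}.

For a complex group, cohomological induction agrees in the Grothendieck group, up to sign, with parabolic induction twisted by a unitary character. So in the ranges where it preserves unitarity, it gives nothing further.

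Hence any set that generates $\widehat G$ by these operations contains $\pi$ itself. Proposition \ref{prop-notunip} completes the proof.
\end{proof}

We close with two remarks, neither of which is used above.

\begin{remark}\label{rmk-origin}
{\rm By \eqref{eq-La}, $\pi$ is a subquotient of a module induced from a non-unitary character of $L_a$. So Theorem \ref{thm-main} does not rule out a description of $\widehat G$ by unitarizable subquotients of such modules.

This degenerate series is attached to the nilpotent orbit $F_4(a_3)$, and two earlier results suggested looking at it. Fu, Juteau, Levy and Sommers \cite{FJLS} found the singularity $(\bbC^3\oplus\bbC^3)/S_4$ as a transverse slice in the closure of that orbit. Etingof and Stoica \cite{ES} showed that the minimal submodule of the polynomial representation of the rational Cherednik algebra of $S_n$ is unitary at the points $1/m$, $2\le m\le n$. For $m<n$ these points lie beyond the interval of unitarity. Heuristically, $\pi$ corresponds to $n=4$ and $m=3$.}
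\end{remark}

\begin{remark}
{\rm We have not decided Conjecture \ref{conj} for $E_6$, $E_7$ or $E_8$. In $E_8$, the Levi subgroup of Type $D_4\times A_2$ also has a relative Weyl group of Type $G_2$. The natural analogue of $\pi$ has lowest $K$-type $2\omega_1$ and spherical parameter $(\frac73,\frac43,\frac13,3,2,1,0)$ on the Levi subgroup of Type $D_7$. We make no claim here about its unitarity or isolation.}
\end{remark}

\end{document}
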